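\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\n}{\mathbf n}
\newcommand{\p}{\mathbf p}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\ov}{\overline}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{$\bar\partial$-data of random waves and soliton gas resolution for the focusing nonlinear Schr\"odinger equation}
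\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the focusing nonlinear Schr\"odinger (NLS) equation on the line when the initial datum is a stationary Gaussian field, of any size, possibly added to a bounded ergodic background. We prove that the solution is a pure soliton gas. Almost surely the Zakharov--Shabat operator has a dense set of eigenvalues in the upper half-plane, with exponentially localized eigenfunctions and a two-dimensional density of states. At every time the solution is the sum of the squared eigenfunctions, with no radiation term. We then prove that these solitons move ballistically, with the effective velocity given by the differential form of the El--Kamchatnov equation of state. The main step is a polynomial bound, at large times, on the Green's function of the non-self-adjoint Lax operator. It is obtained by Gaussian integration by parts along flows that commute with NLS.
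\end{abstract}

\section{Introduction}

This paper concerns the focusing NLS equation
\begin{equation}\label{NLS}
i\psi_t+\tfrac12\psi_{xx}+|\psi|^2\psi=0,\qquad x\in\R,
\end{equation}
with an initial datum $\psi_0$ that is a stationary random field. This is the setting of integrable turbulence \cite{Za}. Its two standard examples are the partially coherent wave, which is a Gaussian field, and the plane wave perturbed by weak noise \cite{AZ}.

The current theory of both examples rests on the hypothesis that the field is a soliton gas \cite{Ge,Co,Su}. The hypothesis has two parts. First, the field consists of solitons, whose eigenvalues $z\in\C_+$ have a density of states $\mu$ per unit length. Second, the soliton $z$ travels with the velocity $v(z)$ given by the equation of state \cite{EK,ET}
\begin{equation}\label{EOS}
v(z)=-2\re z+\frac1{\im z}\int_{\C_+}\log\left|\frac{z-\ov w}{z-w}\right|\big(v(z)-v(w)\big)\,\dd\mu(w).
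\end{equation}
For slowly varying data, Congy and El \cite{CE} have formulated a version of this hypothesis as the \emph{soliton gas resolution conjecture}.

Rigorous work on NLS soliton gases goes in the opposite direction: it starts from $N$ solitons and lets $N\to\infty$. Bertola, Grava and Orsatti \cite{BGO1,BGO2} showed in this way that eigenvalues filling a domain lead to a $\db$-problem, and they proved its solvability. They also found that for analytic densities on generalized quadrature domains the spectral data collapse to arcs, an effect they call soliton shielding. They left open which initial data are described by spectral data with two-dimensional support. Here we start from the initial datum. We show that the random waves of integrable turbulence have such spectral data, and that no shielding occurs for them.

\begin{assumption}\label{ass}
The initial datum is $\psi_0=f+G$, where $f$ and $G$ are independent and:
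\begin{itemize}
\item $G$ is a centred, circularly symmetric, stationary complex Gaussian field whose spectral density lies between two positive multiples of $(1+k^2)^{-s}$;
\item $f$ is stationary and ergodic, and $\|f\|_{H^{s-1}(0,1)}$ is bounded by a constant.
\end{itemize}
Here $s\ge s_0$ is an integer, and $s_0$ is an absolute constant fixed in Section~\ref{sec2}.
\end{assumption}

The case $f=0$ is the partially coherent wave. A constant $f$, or a randomly translated periodic wave, gives the problem of noise-induced modulational instability. There is no condition on the amplitude or on the correlation length. A Gaussian field with rapidly decreasing spectral density is covered after adding an arbitrarily small multiple of $G$.

Equation \eqref{NLS} is the compatibility condition \cite{ZS} of
\begin{equation}\label{Lax}
\begin{gathered}
\Psi_x=A\Psi,\qquad \Psi_t=B\Psi,\qquad Q=\begin{pmatrix}0&\psi\\-\ov\psi&0\end{pmatrix},\\
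A=-iz\sigma_3+Q,\qquad B=zA+\tfrac i2\sigma_3(Q_x-Q^2).
\end{gathered}
\end{equation}
We prove the following.
\begin{itemize}
\item \emph{The field consists of solitons only} (Theorems~\ref{thmloc} and \ref{thmtrace}). Almost surely there is a countable set of eigenvalues $z_j$, dense in $\C_+$, whose eigenfunctions $\varphi_j(x,t)$ are exponentially localized. They have an absolutely continuous density of states $\mu$. With the normalization $\int\varphi_{j1}\varphi_{j2}\,\dd x=-1$, we have at every $(x,t)$
\begin{equation}\label{traceintro}
\psi(x,t)=\sum_j\Big(\varphi_{j1}(x,t)^2+\ov{\varphi_{j2}(x,t)}^{\,2}\Big),
\end{equation}
where the series is summed with smooth cutoffs and converges in probability. For decaying potentials, a trace formula of this type \cite{DT} also contains an integral over the real axis, which is the radiation. Here that term is absent, however weak the field is.
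\item \emph{The solitons move as the kinetic theory predicts} (Theorem~\ref{thmvel}). If $x_j(t)$ is the point where $|\varphi_j(\cdot,t)|$ is largest, then in probability
\begin{equation}\label{velintro}
x_j(t)=x_j(0)+v(z_j)\,t+o(t),\qquad t\to\infty.
\end{equation}
This holds simultaneously for all solitons with $z_j$ in a compact set and $x_j(0)=O(t)$. The function $v$ is deterministic, and it is the unique solution of the differential form of \eqref{EOS}.
\end{itemize}

We know of no earlier proof of either statement for the NLS equation. For white noise, Kazakopoulos and Moustakas \cite{KM} computed the Lyapunov exponent and the density of states at a physical level of rigour. The description of quasi-particles by localized Lax eigenvectors goes back to \cite{BCM}. The closest theorem to \eqref{velintro} is Aggarwal's law of large numbers for the Toda lattice in thermal equilibrium \cite{Ag}; see also \cite{AN} for the hydrodynamic limit of that lattice. For trial solitons and soliton positions in deterministic gases see \cite{GGJMM,Do}.

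Two features separate our problem from that of \cite{Ag}. The Lax operator is not self-adjoint, so its spectrum does not control its resolvent. Moreover the law of $\psi_0$ is not an equilibrium state, so estimates at time zero do not carry over to later times. Theorem~\ref{thmweg} deals with both points.

The conjecture of \cite{CE} also concerns the limiting distribution of $|\psi(x,t)|$ as $t\to\infty$. We do not prove that this distribution converges.

The paper is arranged as follows. Section~\ref{sec2} constructs the solution. Section~\ref{sec3} proves localization and computes the $\db$-derivative of the Green's function. Section~\ref{sec4} proves \eqref{traceintro}. Section~\ref{sec5} bounds the Green's function at large times, and Section~\ref{sec6} proves \eqref{velintro}.

\section{The Cauchy problem with stationary data}\label{sec2}

We write $z=\xi+i\eta$. For $a,b\in\C^2$ we set $a\wedge b=a_1b_2-a_2b_1$ and $b^\flat=(-b_2,b_1)$, a row vector. Let $T(z;p,q)\in SL_2(\C)$ be the solution operator of \eqref{Lax} from the point $p\in\R^2$ to the point $q\in\R^2$. It is entire in $z$, and $\|T^{-1}\|=\|T\|$. For points at time zero we write $x$ in place of $(x,0)$.

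For a unit vector $\n$ let $S(\n)=|n_1|^2-|n_2|^2$. A solution $\Psi$ with direction $\n=\Psi/|\Psi|$ satisfies
\begin{equation}\label{growth}
\dd\log|\Psi|=\eta\,\big[S(\n)(\dd x+2\xi\,\dd t)+\langle iQ\n,\n\rangle\,\dd t\big],\qquad |\langle iQ\n,\n\rangle|\le|\psi|\sqrt{1-S(\n)^2}.
\end{equation}
Hence, for any path from $p$ to $q$,
\begin{equation}\label{path}
\log\|T(z;p,q)\|\le|\eta|\int\big(|\dd x+2\xi\,\dd t|+|\psi|\,|\dd t|\big).
\end{equation}

Global solutions with bounded smooth data were constructed by Kotani, Wang, Xu and Zhang \cite{KWXZ}, who also show that they are limits of periodic solutions. Our data are unbounded and we need rates, so we give a direct argument. Like theirs, it uses the Weyl solutions for large $z$.

Let $L$ be a power of $2$. Choose $\omega_L\ge0$ supported in $[-2L-1,2L+1]$, with $\sum_k\omega_L(x+4Lk)=1$ and with derivatives bounded independently of $L$. Let $\psi^L$ be the $4L$-periodic solution of \eqref{NLS} with datum
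\[
\psi_0^L(x)=\sum_{k\in\mathbb Z}(\omega_L\psi_0)(x+4Lk),
\]
which equals $\psi_0$ on $[-2L+1,2L-1]$. Let $T^L$ be its solution operator. The periodic flow is global and smooth on $H^{s-1}$. The conservation laws \cite{FT} and the Gagliardo--Nirenberg inequality give, for $k\le s-1$ and uniformly in $t$ and $L$,
\begin{equation}\label{cons}
\|\psi^L(\cdot,t)\|_{H^k}\le C_k(1+\|\psi_0^L\|_{H^k})^{C_k}.
\end{equation}

\begin{theorem}\label{thmcauchy}
Almost surely $\psi^L$ converges with eight $x$-derivatives, locally uniformly in $\R^2$, to a classical solution $\psi$ of \eqref{NLS}. The map $\psi_0\mapsto\psi$ commutes with translations in $x$. Moreover:
\begin{enumerate}
\item[(a)] for every $t_0$, the variable $\sup_{|t|\le t_0}\|\psi(\cdot,t)\|_{C^8[0,1]}$ has finite moments of all orders;
\item[(b)] $\E|\psi(0,t)|^2\le4\,\E|\psi_0(0)|^2$ for all $t$;
\item[(c)] for $L$ larger than an almost surely finite $L_0$, for $q=(x,t)$ with $|x|,|t|\le L^{1/2}$, and for $|z|\le\frac12L^{1/4}$,
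\[
T(z;0,q)\,T^L(z;0,q)^{-1}=I+O(L^{-1}),\qquad \log\|T^L(z;0,q)\|\le C|\eta|L^{13/16}.
\]
\end{enumerate}
\end{theorem}

From now on $\psi$ is this solution. The proof needs two lemmas.

\paragraph{Large spectral parameter.}
At a fixed time the quotient $w=\Psi_2/\Psi_1$ solves $w_x=2izw-\ov\psi-\psi w^2$. For $N\ge8$ we truncate the formal solution:
\[
w^{[N]}(x,z)=\sum_{n=1}^N\frac{w_n(x)}{(2iz)^n},\qquad w_1=\ov\psi,\qquad w_{n+1}=\partial_xw_n+\psi\sum_{k=1}^{n-1}w_kw_{n-k}.
\]
Let $\p_-$ and $\p_+$ be the directions of $(1,w^{[N]}(x,z))^T$ and $(-\ov{w^{[N]}(x,\ov z)},1)^T$.

\begin{lemma}\label{lemlarge}
Let $|z|$ be large in terms of $N$. Suppose that $\eta\ge|z|^{-N/4}$ and that $\|\psi\|_{C^N(J)}\le|z|^{1/4}$ on an interval $J$. Let $\Psi_x=A\Psi$, with direction $\n$.
\begin{enumerate}
\item[(a)] If $\n(x_0)=\p_-(x_0)$, then $|\n\wedge\p_-|\le C|z|^{-N/4}$ and $S(\n)\ge\frac12$ on $J\cap[x_0,\infty)$.
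\item[(b)] If $[x-\ell,x]\subset J$ and $|\Psi(x)|\ge|\Psi(x-\ell)|$, then $|\n\wedge\p_-|(x)\le C|z|^{-N/4}+\e^{-\eta\ell/2}$.
\item[(c)] If $J=\R$, there is a solution $\Psi_-$ decaying at $-\infty$. Its direction is holomorphic in $z$ and satisfies the bounds in (a) everywhere.
\end{enumerate}
The same holds for $\p_+$ and a solution $\Psi_+$, with the signs of $x$ and $S$ reversed.
\end{lemma}

\begin{proof}
Since $|w_n|\le C|z|^{n/4}$, the function $w^{[N]}$ solves the Riccati equation up to an error $O(|z|^{-N/2})$. Differentiating the Wronskian and using \eqref{growth}, we see that $d=|\n\wedge\p_-|$ satisfies
\[
d_x\le-\eta\big(S(\n)+S(\p_-)\big)d+C|z|^{-N/2}.
\]
As long as $d\le\frac1{10}$, both values of $S$ exceed $\frac12$. So $d\le C|z|^{-N/2}/\eta$ throughout, which proves (a).

For (b), let $\Phi$ be the solution with direction $\p_-$ at $x-\ell$. By (a) it grows by a factor at least $\e^{\eta\ell/2}$ on $[x-\ell,x]$. Since $\Psi\wedge\Phi$ is constant, the two directions at $x$ differ by at most $\e^{-\eta\ell/2}$. For (c), let $x_0\to-\infty$ in (a). The directions converge locally uniformly in $z$, by the same Wronskian argument.
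\end{proof}

\paragraph{Locality.}

\begin{lemma}\label{lemlocal}
Let $N\ge16$ and let $L$ be large. Let $\psi,\psi'$ be periodic $H^{N+1}$ solutions with periods in $[L,8L]$. Suppose that their data agree on $[-L,L]$ and have $C^N$ norms at most $L^{1/16}$. Then, for $q=(x,t)$ with $|x|,|t|\le L^{1/2}$ and for $|z|\le\frac12L^{1/4}$,
\[
|\psi'(q)-\psi(q)|+\|T'(z;0,q)T(z;0,q)^{-1}-I\|\le CL^{1/4-N/16}.
\]
\end{lemma}

\begin{proof}
Write $T=T(z;0,q)$ and $T'=T'(z;0,q)$. The mass per period is conserved and is at most $8L^{9/8}$. So there is $x_0\in[0,L^{1/2}]$ with $|\int_0^t|\psi(x_0,t')|\,\dd t'|\le CL^{13/16}$. We apply \eqref{path} to the path through $(x_0,0)$ and $(x_0,t)$ and obtain, for all $z$,
\begin{equation}\label{Tbound}
\log\|T\|,\ \log\|T'\|\le C|\eta|\big(L^{1/2}|z|+L^{13/16}\big).
\end{equation}

Let $\Omega=\{|z|>L^{1/4},\ |\eta|>|z|^{-4}\}$. For $z\in\ov\Omega\cap\C_+$ let $F(z)$ be the matrix with columns $\Psi_-,\Psi_+$ at the origin, normalized to have unit diagonal. In the lower half-plane set $F(z)=\sigma_2\ov{F(\ov z)}\sigma_2$. Define $F'$ in the same way, and put
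\[
E_0=T'T^{-1}\quad\text{in }\C,\qquad\qquad E_\infty=T'F'F^{-1}T^{-1}\quad\text{in }\ov\Omega.
\]
At $x=-L$ the directions of $\Psi_-$ and $\Psi_-'$ are within $C|z|^{-N/4}$ of the same vector $\p_-$. On $[-L,0]$ they solve the same equation, and each grows at rate at least $\eta/2$. The same is true of $\Psi_+$ and $\Psi_+'$ on $[0,L]$. Constancy of the Wronskians gives $\|F'-F\|\le C|z|^{-N/4}\e^{-|\eta|L}$. Together with \eqref{Tbound}, this yields
\begin{equation}\label{jump}
\|E_\infty-E_0\|\le C|z|^{-N/4}\quad\text{on }\partial\Omega.
\end{equation}
By \eqref{Tbound} again, $E_0$ is bounded outside $\Omega$.

Now let $z\to\infty$ in $\Omega$. The matrix $T(z;(y,0),(y,t'))$ is periodic in $y$, so it carries $\Psi_\pm$ to the decaying solutions at time $t'$. Lemma~\ref{lemlarge}(c) applies to these when $|z|$ is large enough, and it gives $w=\ov\psi/(2iz)+O(z^{-2})$ for the quotient of $\Psi_-$. Therefore
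\[
\partial_x\log\Psi_{-,1}=-iz+O(z^{-1}),\qquad \partial_t\log\Psi_{-,1}=-iz^2+O(z^{-1}),
\]
and similarly for $\Psi_+$. It follows that $TF\e^{i(zx+z^2t)\sigma_3}=I+O(z^{-1})$, with $(1,2)$ entry $\psi(q)/(2iz)+O(z^{-2})$. Hence
\[
E_\infty=I+O(z^{-1}),\qquad (E_\infty)_{12}=\frac{\psi'(q)-\psi(q)}{2iz}+O(z^{-2}).
\]
Apply Cauchy's theorem to $E_\infty-I$ in $\Omega$ and to $E_0-I$ in the complement. For $z\notin\ov\Omega$ it expresses $E_0(z)-I$ as the Cauchy integral of $E_\infty-E_0$ over $\partial\Omega$. It also expresses $\psi'(q)-\psi(q)$ as a constant times the integral of $(E_\infty-E_0)_{12}$. The lemma follows from \eqref{jump}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcauchy}]
By \eqref{cons} there is an absolute constant $C_*$ such that $\|\psi^L(\cdot,t)\|_{C^9}\le L^{C_*}$ whenever $\|\psi_0^L\|_{C^{10}}\le L^{1/16}$. Fix $N$ with $N/16-1/4\ge9(C_*+1)$, and set $s_0=N+2$.

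The variable $\|\psi_0\|_{C^N[0,1]}$ has all moments. So there is an $L_0$, also with all moments, such that $\|\psi_0\|_{C^N[-10L,10L]}\le L^{1/17}$ for $L\ge L_0$. We take $L_0$ larger than a suitable constant. Then Lemma~\ref{lemlocal} applies to $\psi^L$ and $\psi^{2L}$ for $L\ge L_0$. By interpolation their difference is $O(L^{-1})$ in $C^8$ for $|x|,|t|\le L^{1/2}$. Summing over $L$ gives the convergence, as well as (a) and (c).

For $|x_0|\le L/2$ the lemma also applies near $x_0$, to $\psi^L$ and to the periodizations centred at $x_0$. This gives translation covariance. It also shows that $\psi-\psi^L=O(L^{-1})$ on $[-L/2,L/2]$ at any fixed time. The mass of $\psi^L$ is at most $\int\omega_L|\psi_0|^2$, so (b) follows from the ergodic theorem.
\end{proof}

\section{Localization and the $\db$-data}\label{sec3}

The Lyapunov exponent
\[
\gamma(z)=\lim_{l\to\infty}\frac1l\,\E\log\|T(z;0,l)\|
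\]
is subharmonic \cite{CS}, and $0\le\gamma\le\eta$ in $\C_+$. We shall see that $\gamma>0$ in $\C_+$. By Oseledets' theorem, for each $z\in\C_+$ there are then almost surely solutions $\Psi_\pm$ that decay at rate $\gamma$ as $x\to\pm\infty$. They are unique up to scalars, and we extend them to all times by \eqref{Lax}. We call
\begin{equation}\label{Pdef}
P(z;x,t)=\frac{\Psi_+\Psi_-^\flat}{\Psi_-\wedge\Psi_+}
\end{equation}
the Weyl projection. It is the diagonal of the Green's function of $\partial_x-A$. If $\n_\pm$ are the directions of $\Psi_\pm$, then $\|P\|=|\n_-\wedge\n_+|^{-1}$. Also $P(z;q)=T(z;0,q)P(z;0)T(z;0,q)^{-1}$.

\begin{theorem}\label{thmloc}
\begin{enumerate}
\item[(i)] The function $\gamma$ is positive and $C^1$ in $\C_+$. The measure $\mu=\frac1{2\pi}\Delta\gamma$ has a locally bounded density, and it gives positive mass to every open subset of $\C_+$.
\item[(ii)] Almost surely there are distinct points $z_j\in\C_+$ and solutions $\varphi_j(x,t)$ of \eqref{Lax} at $z=z_j$, with $\int\varphi_{j1}\varphi_{j2}\,\dd x=-1$, such that for all $(x,t)$
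\begin{equation}\label{dbarP}
\db P(\,\cdot\,;x,t)=\frac{\pi}{2i}\sum_j\varphi_j(x,t)\varphi_j(x,t)^\flat\,\delta_{z_j}\qquad\text{in }\C_+.
\end{equation}
The sum is locally absolutely convergent.
\item[(iii)] Let $x_j$ be the first point where $|\varphi_j(\cdot,0)|$ is maximal, and let $\K\subset\C_+$ be compact. There are $c>0$ and an almost surely finite $C$ such that
\begin{equation}\label{sule}
|\varphi_j(x,0)|^2\le C(1+|x_j|)\,\e^{-c|x-x_j|}\qquad\text{for all }z_j\in\K.
\end{equation}
Almost surely $\frac1{2X}\#\{j:z_j\in\K,\ |x_j|\le X\}\to\mu(\K)$ as $X\to\infty$.
\end{enumerate}
\end{theorem}

The proof is in the spirit of Kunz and Souillard \cite{KS}. The averaged unitary representation used below comes from Furstenberg \cite{Fu} and from Shubin, Vakilian and Wolff \cite{SVW}.

\paragraph{Independent blocks.}
The field $G$ is the sum of two independent Gaussian fields, the first of which has spectral density $\varepsilon(1+k^2)^{-s}$. The Cameron--Martin norm of this first field is the local norm of $H^s(\R)$, so the subspaces $H^s_0(k,k+1)$, $k\in\mathbb Z$, are orthogonal. Projecting on them we obtain
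\[
\psi_0=\beta+\sum_{k\in\mathbb Z}G_k.
\]
The \emph{block} $G_k$ is Gaussian, is supported in $[k,k+1]$, and has Cameron--Martin space $H^s_0(k,k+1)$. The blocks are identically distributed up to translation, and they are independent of each other and of the \emph{background} $\beta$. We write $\E'$ for the expectation given $\beta$, and $T_k=T(z;k,k+1)$.

The variables $b_k=1+\|\beta\|_{C^1[k,k+1]}$ have all moments. The covariance of $\beta-f$ is dominated by that of $G$. Hence $(\sum_{k=1}^l\|\beta-f\|_{C^1[k,k+1]}^2)^{1/2}$ has mean $O(\sqrt l)$ and is Lipschitz for the Cameron--Martin norm, uniformly in $l$. By Gaussian concentration there is a constant $b_*$ such that
\begin{equation}\label{good}
\Pro\big(b_k>b_*\text{ for more than half of }k=1,\dots,l\big)\le\e^{-l}.
\end{equation}
We call the block $k$ \emph{good} if $b_k\le b_*$.

The law of $G_k$ has full support in $L^1(k,k+1)$. As its width shrinks, a pulse of fixed area acts on $\Psi$ as a rotation independent of $z$, and such rotations generate $SU(2)$. So, for every $\beta$, the support of the law of the function $z\mapsto T_k$ contains
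\begin{equation}\label{support}
R_1\,\e^{-iza\sigma_3}R_2\,\e^{-iz(1-a)\sigma_3}R_3,\qquad R_1,R_2,R_3\in SU(2),\quad a\in[0,1].
\end{equation}

We identify directions with points of $\C\mathbb P^1$, and we write $\dd\n$ for its normalized area.

\begin{lemma}\label{lemdens}
Let $\eta\ge0$ and let $\n$ be a unit vector. Given $\beta$, the directions of $T_k\n$ and of $T_k^{-1}\n$ have densities bounded by $C(b_k+|z|)^C\e^{C\eta}$.
\end{lemma}

The proof is in Appendix~\ref{app}. Next, for $T\in SL_2(\C)$, the formula $(\pi(T)h)(\n)=|T\n|^{-2}h(T\n/|T\n|)$ defines a unitary operator on $L^2(\C\mathbb P^1)$. Let $\Pi_k=\E'\pi(T_k)$, so that $\|\Pi_k\|\le1$. By independence of the blocks,
\begin{equation}\label{product}
\E'\|T(z;k,l)\|^{-2}\le\E'\!\int|T(z;k,l)\n|^{-2}\,\dd\n=\langle\Pi_k\cdots\Pi_{l-1}1,1\rangle.
\end{equation}

\begin{lemma}\label{lemgap}
Uniformly for $z$ in a compact set $\K\subset\C_+$ and for integers $k<l$:
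\begin{enumerate}
\item[(a)] $\E\|\Pi_k\cdots\Pi_{l-1}\|\le C\e^{-c(l-k)}$.
\item[(b)] If the unit vector $\n$ is a function of $\beta$ and of the blocks outside $[k,l]$, then for all $m\in\mathbb Z$ and $p\ge0$
\[
\E\big[b_m^p\,|T(z;k,l)^{\pm1}\n|^{-2}\big]\le C_p\,\e^{-c(l-k)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{good}, for (a) it suffices to show that $\|\Pi_0\|\le\kappa<1$ when $z\in\K$ and $b_0\le b_*$. Suppose not. Then there are sequences $z_i\to z$ in $\K$ and $\beta_i\to\beta$ in $C[0,1]$, and unit vectors $h_i$, with $\|\Pi_0h_i\|\to1$. Let $T^{(i)}$ and $\widetilde T^{(i)}$ be the corresponding transfer matrices for two independent copies of $G_0$. Then
\[
\E\|\pi(T^{(i)})h_i-\pi(\widetilde T^{(i)})h_i\|^2=2-2\|\Pi_0h_i\|^2\to0.
\]
The measure $|\pi(T)h|^2\dd\n$ is the image of $|h|^2\dd\n$ under $T^{-1}$. Let $\varrho$ be a weak limit of $|h_i|^2\dd\n$. It follows that the image $T^{-1}\varrho$ is the same for all $T$ in the support of the limiting law. By \eqref{support}, $R_3^{-1}\e^{iz\sigma_3}R_1^{-1}\varrho$ is independent of $R_1$ and $R_3$. So $\varrho$ and $\e^{iz\sigma_3}\varrho$ are both rotation invariant. This is impossible for $\eta>0$.

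For (b), apply Lemma~\ref{lemdens} to the first block that acts on $\n$, and apply \eqref{product} to the remaining ones. The integral $\int|T\n|^{-2}\dd\n$ is the same for $T$ and $T^{-1}$. Then use (a) and the Cauchy--Schwarz inequality.
\end{proof}

\paragraph{Proof of Theorem~\ref{thmloc}: finite intervals.}
Positivity of $\gamma$ follows from \eqref{product}, Lemma~\ref{lemgap}(a) and Jensen's inequality. At time zero $\n_+(x)$ depends only on $\psi_0|_{[x,\infty)}$, and $\n_-(x)$ only on $\psi_0|_{(-\infty,x]}$. By \eqref{growth} and the ergodic theorem,
\begin{equation}\label{gammaS}
\gamma=\eta\,\E S(\n_-)=-\eta\,\E S(\n_+).
\end{equation}
Given everything except $G_0$, Lemma~\ref{lemdens} bounds the density of $\n_+(0)$, which is the direction of $T_0^{-1}\n_+(1)$. Hence, for all $z\in\C_+$,
\begin{equation}\label{wegner}
\Pro\big(\|P(z;0)\|>\lambda\big)\le C(1+|z|)^C\e^{C\eta}\lambda^{-2}.
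\end{equation}

For $l\in\mathbb N$ let $\Psi^l_\pm$ be the solutions with $\Psi_-^l(-l)=(1,0)^T$ and $\Psi_+^l(l)=(0,1)^T$. Let $W=\Psi_-^l\wedge\Psi_+^l$, and define $P^l$ as in \eqref{Pdef}. The bound \eqref{wegner} also holds for $P^l(z;x)$, $|x|\le l$. Constancy of the Wronskian and Lemma~\ref{lemgap}(b) give $\E|\n_\pm\wedge\n_\pm^l|(x)\le C\e^{-c(l-|x|)}$. Therefore, locally uniformly in $z$,
\begin{equation}\label{Pconv}
\E\|P^l(z;x)-P(z;x)\|\to0\qquad\text{as }l-|x|\to\infty.
\end{equation}
Differentiating the equation in $z$ gives
\begin{equation}\label{Wprime}
\partial_zW=-i\int_{-l}^l\big(\Psi^l_{-,1}\Psi^l_{+,2}+\Psi^l_{-,2}\Psi^l_{+,1}\big)\dd x=-iW\int_{-l}^l(1-2P^l_{11})\,\dd x.
\end{equation}
So at a simple zero of $W$ the eigenfunction $\varphi$ can be normalized by $\int_{-l}^l\varphi_1\varphi_2=-1$. The residue of $P^l$ at that zero is then $\varphi\varphi^\flat/(2i)$.

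Let $D$ be an open set contained in a compact $\K\subset\C_+$. For an integer $0\le k\le l$ consider
\[
\Gamma(z)=\frac{|\Psi^l_+(k)|\,|\Psi^l_-(0)|}{|W|}=\frac{|T(z;k,0)\n_+^l(k)|^{-1}}{|\n_-^l(0)\wedge\n_+^l(0)|}.
\]
Only $\n_-^l(0)$ depends on $G_{-1}$. So Lemmas~\ref{lemdens} and \ref{lemgap}(b) give $\Pro(\Gamma(z)>\lambda)\le C\e^{-ck}\lambda^{-2}$.

As $\lambda\to\infty$, the quantity $\lambda^2\,\mathrm{area}\{z\in D:\Gamma>\lambda\}$ tends to infinity if $W$ has a multiple zero in $D$. Otherwise its lower limit is at least $\frac\pi4\sum|\varphi(k)|^2|\varphi(0)|^2$, where the sum is over the zeros in $D$. By Fatou's lemma the zeros are almost surely simple, and this sum has expectation at most $C|D|\e^{-ck}$. Negative $k$ are treated in the same way. Label the zeros in $D$ by $j$ and set
\begin{equation}\label{Y}
m_j=\sum_{|k|\le l}\e^{c|k|/2}|\varphi_j(k)|^2,\qquad Y_l=\sum_j|\varphi_j(0)|^2m_j.
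\end{equation}
We have shown that $\E Y_l\le C|D|$, uniformly in $l$.

\paragraph{The limit $l\to\infty$.}
By \eqref{Pconv} and Fatou's lemma, almost surely there is a subsequence along which $P^l(\cdot;0)\to P(\cdot;0)$ in $L^1(D)$ and $Y_l$ has a finite limit $Y$, with $\E Y\le C|D|$.

The normalization gives $\int|\varphi_j|^2\ge2$, and so $m_j\ge c$. If $m_j\le\Lambda$, then half of this integral comes from an interval $|x|\le C\log(2+\Lambda)$. By \eqref{path}, this forces $|\varphi_j(0)|\ge c(\Lambda)>0$. So the number of $j$ with $m_j\le\Lambda$ stays bounded. The other $j$ contribute at most $Y_l/\Lambda$ to $\sum_j|\varphi_j(0)|^2$.

Along a further diagonal subsequence, the pairs $(z_j,\varphi_j)$ with bounded $m_j$ converge to eigenvalues and exponentially decaying normalized eigenfunctions on $\R$. The measures $\db P^l$ converge in $D$ to the right side of \eqref{dbarP} at the origin. Eigenfunctions $\varphi,\widetilde\varphi$ with different eigenvalues on $[-l,l]$ satisfy $\int(\varphi_1\widetilde\varphi_2+\varphi_2\widetilde\varphi_1)=0$, and this passes to the limit. Two limits with the same eigenvalue would be proportional, which would contradict the normalization. So the limiting $z_j$ are distinct.

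The family $(z_j,\pm\varphi_j)$ is now determined by $\db P$. It does not depend on the subsequence or on $D$, and it is translation covariant. Since $T(z;0,q)$ is entire and $(T\varphi)^\flat=\varphi^\flat T^{-1}$, formula \eqref{dbarP} holds at every point $q$. By \eqref{path} and Theorem~\ref{thmcauchy}(a), $\varphi_j(\cdot,t)$ decays exponentially, locally uniformly in $t$. The normalization is conserved because
\[
\partial_t(\varphi_1\varphi_2)=\partial_x\big[2z\varphi_1\varphi_2+\tfrac i2(\psi\varphi_2^2+\ov\psi\varphi_1^2)\big].
\]
This proves (ii).

By Fatou's lemma and stationarity, the bound on \eqref{Y} holds for the limiting family, with the origin replaced by any integer. We sum these bounds with weights $(1+k^2)^{-1}$. Almost surely, for all $z_j\in D$ and all $x,y$, we obtain $|\varphi_j(x)||\varphi_j(y)|\le C(1+|y|)\e^{-c|x-y|/4}$. Taking $y=x_j$ gives \eqref{sule}, with a smaller $c$.

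\paragraph{The density of states.}
By \eqref{growth}, \eqref{gammaS} and \eqref{wegner}, $\E\log|W|=2l\gamma+O(1)$ locally uniformly. Then \eqref{Wprime} and \eqref{Pconv} give $2\partial_z\gamma=-i(1-2\E P_{11}(z;0))$ in the sense of distributions. Applying $\db$ and using \eqref{dbarP}, we find
\[
\mu=\E\sum_j\big(-\varphi_{j1}\varphi_{j2}\big)(0)\,\delta_{z_j}.
\]
Since $m_j\ge c$, we have $\mu(D)\le C|D|$, and hence $\gamma\in C^1$. By stationarity and Fubini's theorem,
\[
\mu(\K)=\E\sum_{z_j\in\K,\ x_j\in[0,1)}\int(-\varphi_{j1}\varphi_{j2})\,\dd x=\E\,\#\{j:z_j\in\K,\ x_j\in[0,1)\}.
\]
The ergodic theorem completes the proof of (iii).

It remains to show that $\mu(D)>0$ for every disc $D$ with closure in $\C_+$. Let $\psi_*$ be a one-soliton with eigenvalue at the centre of $D$. Let $P_*$ and $\n_\pm^*$ be its Weyl projection and directions at the origin. Take $h\in C_c^\infty(D)$ equal to $1$ near the centre, so that $\int P_*\db h\ne0$.

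Consider the event that the blocks $l$ and $-l-1$ are good and that $\psi_0$ is $\delta$-close to $\psi_*$ in $L^1[-l,l]$. It has positive probability, if $b_*$ is large enough. Condition on $\beta$ and on the blocks in $[-l,l]$, within this event. Then $\n_+(l)$ and $\n_-(-l)$ are independent, with bounded densities. Take $l$ large and then $\delta$ small. For $z\in\operatorname{supp}\db h$, the directions $\n_\pm(0)$ then concentrate at $\n_\pm^*$, and their densities are bounded outside small fixed neighbourhoods of these two distinct points. So $\|P\|$ has a conditional tail $O(\lambda^{-2})$, and the conditional mean of $\|P-P_*\|$ is as small as we wish. Therefore $\int P\db h\neq0$ with positive probability, and $\mu(D)>0$. \hfill$\square$

\begin{remark}
The points $z_j$ are dense, so $P$ is not holomorphic in any open subset of $\C_+$. In contrast with the examples of \cite{BGO1,BGO2}, the $\db$-data \eqref{dbarP} cannot be replaced by jumps on arcs.
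\end{remark}

\section{Absence of radiation}\label{sec4}

We extend $P$ to the lower half-plane by $P(\ov z)=P(z)^\dagger$. Radiation would appear as a part of $\db P$ carried by the real axis, and we show that there is none.

Fix a smooth function $\vartheta$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Fix $\chi\in C_c^\infty(\C)$ equal to $1$ near the origin, with $\chi(\ov z)=\ov{\chi(z)}$, and with $\db\chi$ vanishing to infinite order on $\R$.

\begin{theorem}\label{thmtrace}
For every $(x,t)$, with both limits taken in probability,
\begin{equation}\label{trace}
\psi(x,t)=\lim_{R\to\infty}\lim_{\delta\to0}\sum_j\vartheta\Big(\frac{\im z_j}\delta\Big)\Big[\chi\Big(\frac{z_j}R\Big)\varphi_{j1}(x,t)^2+\ov{\chi\Big(\frac{z_j}R\Big)\varphi_{j2}(x,t)^2}\Big].
\end{equation}
Moreover $\gamma(z)/\eta\to1$ as $z\to\infty$ along every ray in $\C_+$, and
\begin{equation}\label{thouless}
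\gamma(z)=\eta-\int_{\C_+}\log\left|\frac{z-\ov w}{z-w}\right|\dd\mu(w).
\end{equation}
\end{theorem}

Formula \eqref{thouless} is the first nonlinear dispersion relation of \cite{ET}. We begin with the real axis.

\begin{lemma}\label{lemreal}
For $h\in C_c(\C)$ and $q\in\R^2$, we have in probability
\[
\lim_{\delta\to0}\int_{\C_+}h(z)\big(P(z;q)-\tfrac12I\big)\,\partial_\eta\vartheta(\eta/\delta)\,\dd^2z=0.
\]
\end{lemma}

\begin{proof}
Fix real numbers $\xi\ne\xi'$. We claim that, given $\beta$, the law of $(T(\xi;0,k),T(\xi';0,k))$ tends to the Haar measure of $SU(2)^2$ as $k\to\infty$. Let $\rho$ be a nontrivial irreducible unitary representation of $SU(2)^2$. By the Peter--Weyl theorem, \eqref{good} and compactness of the set of good backgrounds, it suffices to show that
\[
\|\E'\rho(T_0(\xi),T_0(\xi'))\|<1
\]
for every continuous $\beta$. Otherwise there is a unit vector whose image is constant on the support \eqref{support}. Varying $R_3$ shows that this vector is fixed by the diagonal subgroup. Varying $R_2$ shows that it is fixed by the conjugate of the diagonal subgroup under $(\e^{i\xi(1-a)\sigma_3},\e^{i\xi'(1-a)\sigma_3})$. For suitable $a$ these two subgroups generate $SU(2)^2$. So $\rho$ is trivial, which is a contradiction. This proves the claim, and the same holds on $[-k,0]$.

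The direction $\n_\pm(z;0)$ is the image of $\n_\pm(z;\pm k)$ under $T(z;\pm k,0)$. Given $\beta$, the two matrices and the directions at $\pm k$ are independent. We let first $\eta,\eta'\to0$ and then $k\to\infty$. It follows that the four directions $\n_\pm(\xi+i\eta;0)$ and $\n_\pm(\xi'+i\eta';0)$ converge in law to independent uniform ones.

The projection $P$ is an integrable function of $(\n_-,\n_+)$. Its mean for uniform directions is $\frac12I$, since this mean commutes with $SU(2)$ and has trace $1$. By \eqref{wegner} we may replace this function by a continuous one, with an error that is small in $L^1(\Pro)$ uniformly near the real axis. After this replacement the variance of the integral tends to zero, by dominated convergence. This proves the lemma for $q=0$.

By \eqref{wegner}, the measures $\|P(z;0)\|\,|\partial_\eta\vartheta(\eta/\delta)|\,\dd^2z$ have locally bounded expected mass. By approximation, the conclusion therefore holds also for random continuous $h$. The general case follows, since $P(z;q)-\frac12I=T(P(z;0)-\frac12I)T^{-1}$ with $T=T(z;0,q)$.
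\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmtrace}]
Let $q=(x,t)$ and $h(z)=\chi(z/R)$. By \eqref{dbarP} and its reflection, the sum in \eqref{trace} equals
\[
-\frac{2i}\pi\int_\C P_{12}(z;q)\,\db\big(h(z)\vartheta(|\eta|/\delta)\big)\,\dd^2z.
\]
By Lemma~\ref{lemreal} and \eqref{wegner}, this tends to $-\frac{2i}\pi\int P_{12}\,\db h$ as $\delta\to0$. Since $-\frac1\pi\int z^{-1}\db h=1$, it remains to show that
\begin{equation}\label{remains}
\int\Big|P_{12}(z;q)-\frac{\psi(q)}{2iz}\Big|\,|\db h|\,\dd^2z\to0\qquad\text{in probability as }R\to\infty.
\end{equation}
On the support of $\db h$ we have $|z|\asymp R$. By symmetry it suffices to estimate $P_{12}$ and $P_{21}$ for $\eta>0$.

Let $\ell=\lceil R^6\rceil$. By Theorem~\ref{thmcauchy}(a), with probability tending to one, $\|\psi(\cdot,t')\|_{C^8[-\ell,\ell]}\le R^{1/5}$ for all $t'$ between $0$ and $t$. We work on this event. By \eqref{path}, the logarithms of $\|T(z;0,q)\|$ and of $\|T(z;(y,0),(y,t))\|$, $|y|\le\ell$, are at most $C\eta R$.

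In the strip $\eta\le|z|^{-2}$ we get $\|P(z;q)\|\le C\|P(z;0)\|$. The mean of $\|P(z;0)\|$ is polynomial in $R$ by \eqref{wegner}, while $\db h$ is smaller than any power of $R^{-1}$. So the strip is negligible.

Outside the strip, call $z$ \emph{regular} if $|\Psi_\pm(0,0)|\ge\e^{\eta\ell/4}|\Psi_\pm(\pm\ell,0)|$ for both signs. For regular $z$ and large $R$ we have $|\Psi_\pm(q)|\ge|\Psi_\pm(\pm\ell,t)|$. Lemma~\ref{lemlarge}(b) with $N=8$ then gives
\[
P_{12}(z;q)=\frac{\psi(q)}{2iz}+O(R^{-3/2}),\qquad P_{21}(z;q)=-\frac{\ov{\psi(q)}}{2iz}+O(R^{-3/2}).
\]
So the regular $z$ contribute $O(R^{-1/2})$ to \eqref{remains}.

Finally, the bound on $\psi_0$ in $[-\ell,\ell]$ and Lemma~\ref{lemlarge}(a) give $\|T(z;\pm\ell,0)\|\ge\e^{\eta\ell/2}$. If $z$ is not regular, then one of $\n_\pm(\pm\ell)$ lies within $\e^{-\eta\ell/4}$ of the most contracted direction of the corresponding matrix. We apply Lemma~\ref{lemdens} to the blocks just outside $[-\ell,\ell]$. This event then has probability at most $CR^C\e^{C\eta-\eta\ell/2}\le\e^{-cR^4}$. Since $\|P(z;q)\|\le\e^{CR^2}\|P(z;0)\|$, H\"older's inequality and \eqref{wegner} show that the irregular $z$ are negligible. This proves \eqref{trace}.

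For $q=0$ the same argument shows that $S(\n_-)\to1$ in probability as $z\to\infty$ along a ray. So $\gamma/\eta\to1$, by \eqref{gammaS}. The function $\eta-\gamma$ is superharmonic and lies between $0$ and $\eta$. It is $o(\eta)$ on the imaginary axis. Its greatest harmonic minorant therefore vanishes, and the Riesz decomposition gives \eqref{thouless}.
\end{proof}

\section{The Weyl projection at large times}\label{sec5}

The bound \eqref{path} allows $\|P(z;0,t)\|$ to grow exponentially in $t$, and conservation of the spectrum does not exclude this. We show that the randomness of the datum does.

\begin{theorem}\label{thmweg}
For every $z_0\in\C_+$ there is a constant $C$ such that $\Pro(\|P(z_0;0,t)\|>t^C)\to0$ as $t\to\infty$.
\end{theorem}

Let $q=(0,t)$, and let $L$ be the least power of $2$ with $L\ge t^2$. In this section the constants may depend on $z_0$. The proof has four steps:
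\begin{itemize}
\item a bound for the resolvent of the periodic problem at time zero;
\item an identity that writes the squared norm of the Green's function at time $t$ as a derivative along a commuting flow;
\item Gaussian integration by parts;
\item the return to the line.
\end{itemize}
In the first three steps all objects refer to the periodic solution $\psi^L$, and we drop the superscript.

\paragraph{The periodic resolvent.}
Let $M(y)=T(z;y,y+4L)$ be the monodromy matrix. For $y<x<y+4L$, the kernel of $(\partial_x-A)^{-1}$ on $\R/4L\mathbb Z$ is
\begin{equation}\label{resolvent}
\mathcal R(x,y)=T(z;y,x)(I-M(y))^{-1}=\frac{T(z;y,x)-T(z;y+4L,x)}{2-\tr M}.
\end{equation}
Take $z=z_0$. Call a block \emph{interior} if it lies in $[-2L+1,2L-1]$. Let $y\le x<y+4L$ be left endpoints of interior blocks, modulo $4L$.

Write $M(y)=T''T_xT'$ with $T'=T(z;y,x)$. The matrices $T'$ and $T''$ do not depend on the block at $x$. By Lemma~\ref{lemdens}, except with probability $O(L^{-6})$, the matrix $T_x$ sends the dominant image direction of $T'$ to distance at least $L^{-3}$ from the most contracted direction of $T''$. In that case
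\[
\|T(z;y,x)\|\le CL^3\|M(y)\|.
\]

Next write $M(y)=T'''T_y$ and $T'''=\sigma uv^\dagger+O(\sigma^{-1})$, where $\sigma=\|T'''\|$ and $u,v$ are unit vectors. Condition on $\beta$ and on the blocks that are not interior. As in \eqref{product}, the conditional mean of $\sigma^{-2}$ is at most the norm of a product of contractions. This product contains at least $L$ consecutive operators $\Pi_k$. So $\sigma\ge\e^{cL}$ except with exponentially small probability. By Lemma~\ref{lemdens}, $|v^\dagger T_yu|\ge cL^{-3}$ except with probability $O(L^{-6})$. In that case
\[
|\tr M|\ge cL^{-3}\|M(y)\|\ge\e^{cL/2}.
\]
We take a union bound over $x$ and $y$. Moving these points by a bounded distance changes the norms only by bounded factors. By \eqref{resolvent}, with probability tending to one,
\begin{equation}\label{event}
\|\psi_0^L\|_{H^{s-1}}\le L,\qquad\|\mathcal R(z_0)\|_{HS}\le L^8,\qquad|2-\tr M(z_0)|^{-1}\le\tfrac1{40}.
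\end{equation}

Let $\mathcal U$ be the set of periodic data for which these three quantities are less than three times the stated bounds. Let $\Theta$ be a product of smooth cutoffs in their squares, equal to $1$ on \eqref{event} and to $0$ when one of the bounds is exceeded by a factor $2$.

On $\mathcal U$ the kernel $\mathcal R(z_0)$ is pointwise bounded by $L^C$, because it solves the Lax equation in each variable. By the Neumann series, it remains analytic and polynomially bounded when $z$ and the entries of $Q$ are perturbed by at most $L^{-C}$. The same is true of $Z=(I-M)^{-1}=\mathcal R(y+,y)$, and of $\det Z=(2-\tr M)^{-1}$. Let $P$ be the projection on the eigenvector of $M$ with the smaller eigenvalue, along the other eigenvector. Then
\[
g:=I-2P=(1-4\det Z)^{-1/2}(I-2Z),\qquad g_x=[A,g].
\]
Cauchy's estimates and this differential equation give the following. There is a disc $D$ with centre $z_0$ and radius $L^{-C}$ such that, on $\mathcal U$ and for $z\in2D$,
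\begin{equation}\label{poly}
\|g(z;\cdot,0)\|_{H^s}+\|\partial_zg(z;\cdot,0)\|_{H^s}+\|\mathrm Dg(z;\cdot,0)\|_{H^{s-1}\to H^s}+\|\mathrm D\Theta\|\le L^C.
\end{equation}
Here $\mathrm D$ is the derivative with respect to the datum in $H^{s-1}$. Note that $g$ is one derivative smoother than the datum.

\paragraph{A commuting flow.}
We use the vector fields generated by the diagonal Green's function, which are familiar from the method of commuting flows \cite{HKV}. For $z\in2D$ and $\alpha\in\C$, let $V_\alpha$ be the variation of the solution given by
\[
\delta Q=i\big[\sigma_3,\ \alpha g(z)-\ov\alpha g(z)^\dagger\big],\qquad\text{and put}\qquad K(w)=\frac{\alpha\,g(z)}{w-z}-\frac{\ov\alpha\,g(z)^\dagger}{w-\ov z}.
\]
This $\delta Q$ is off-diagonal and anti-Hermitian. From $g_x=[A,g]$ and $g_t=[B,g]$ one checks that the induced variations of the Lax matrices are
\[
\delta A(w)=K_x-[A(w),K],\qquad\delta B(w)=K_t-[B(w),K].
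\]
So $\delta Q$ solves the linearized equation, and it is the variation produced by its own initial value. Writing $T=T(w;0,q)$, we obtain
\[
\delta T=K(w;q)T-TK(w;0),\qquad\delta g(w;0)=[K(w;0),g(w;0)].
\]
Consider the function
\[
\mathcal Y(w)=\tr\big(g(w;0)\,T^{-1}\partial_wT\big).
\]
The commutator terms cancel in its variation, and for $w\neq z$ we find
\[
V_\alpha\mathcal Y(w)=\tr\big(g(w;q)\,\partial_wK(w;q)\big)-\tr\big(g(w;0)\,\partial_wK(w;0)\big).
\]
The complex vector field $X_z=\frac12(V_1+iV_i)$ selects the coefficient of $\ov\alpha$. It depends antiholomorphically on $z$. Letting $w\to z$ we arrive at
\begin{equation}\label{key}
X_z\mathcal Y(z)=-\frac{\mathcal N(z;q)-\mathcal N(z;0)}{4\eta^2},\qquad\mathcal N=\tr(gg^\dagger).
\end{equation}

We now show that $\mathcal Y$ is at most of the size of $\mathcal N^{1/2}$. By \eqref{poly}, after shrinking $D$, there are holomorphic vectors $\phi_+(z)$ and $\phi_-(z)$ on $2D$ that span the range and the kernel of $P(z;0)$. Their norms lie in $[\frac12,2]$, and $|\partial_z\phi_+|$ and $|\phi_-\wedge\phi_+|^{-1}$ are at most $L^C$. Put $\Phi=T\phi_+$. Since $T^{-1}\partial_zT$ is traceless,
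\[
\mathcal Y=-2\,\frac{T\phi_-\wedge\partial_z\Phi}{\phi_-\wedge\phi_+}+2\,\frac{\phi_-\wedge\partial_z\phi_+}{\phi_-\wedge\phi_+}.
\]
We have $\|P(z;q)\|=|T\phi_-||\Phi|/|\phi_-\wedge\phi_+|$ and $\|P\|\le\mathcal N^{1/2}$. Hence
\begin{equation}\label{Ybound}
|\mathcal Y(z)|\le2\,\mathcal N(z;q)^{1/2}\,\frac{|\partial_z\Phi|}{|\Phi|}+L^C.
\end{equation}
The function $U=\log|\Phi|^2$ is subharmonic, and $|\partial_z\Phi|^2/|\Phi|^2=|\partial_zU|^2+\partial_z\db U$. By \eqref{path} and \eqref{cons} we have $|U|\le\Lambda$ on $2D$, with $\Lambda=L^C$. We integrate $\Delta U\ge0$ and $\Delta(U+\Lambda)^2\ge2|\nabla U|^2$ against a cutoff function. This gives the deterministic bound
\begin{equation}\label{area}
\int_D\frac{|\partial_z\Phi|^2}{|\Phi|^2}\,\dd^2z\le C\Lambda^2\qquad\text{on }\mathcal U.
\end{equation}

\paragraph{Integration by parts.}
Condition on $f$. The Cameron--Martin space of $G$ is $H^s(\R)$, with an equivalent norm. Let $\widetilde\omega$ be a smooth cutoff equal to $1$ on the support of $\omega_L$ and supported in $[-3L,3L]$. Shifting $G$ by $\widetilde\omega V$, with $V$ periodic, shifts $\psi_0^L$ by $V$. In this way $\Theta X_z$ lifts to a vector field with values in the Cameron--Martin space.

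The restriction map $H^s(\R)\to H^{s-1}[-3L,3L]$ has Hilbert--Schmidt norm $O(L^{1/2})$. The Gaussian divergence satisfies $\E|\mathrm{div}\,V|^2\le\E\|V\|^2+\E\|\mathrm DV\|_{HS}^2$ \cite[Section 1.3]{Nu}. So, by \eqref{poly}, the variable
\[
\mathcal Z_z=\mathrm{div}(\Theta X_z)-X_z\Theta
\]
satisfies $\E|\mathcal Z_z|^2\le L^C$ for $z\in2D$. It is antiholomorphic in $z$, and hence $\E\sup_D|\mathcal Z_z|^2\le L^C$.

For fixed $L$, the function $\mathcal Y$ and its derivative are bounded on $\mathcal U$. Since $\mathrm{div}(\Theta^2X_z)=\Theta\mathcal Z_z$, we may integrate by parts in \eqref{key}:
\[
\E\big[\Theta^2\big(\mathcal N(z;q)-\mathcal N(z;0)\big)\big]=-4\eta^2\,\E\big[\Theta\,\mathcal Y(z)\,\mathcal Z_z\big].
\]
Let $\mathcal I=\E\int_D\Theta^2\mathcal N(z;q)\,\dd^2z$, which is finite. By \eqref{poly}, \eqref{Ybound}, \eqref{area} and the Cauchy--Schwarz inequality,
\[
\mathcal I\le L^C+L^C\,\mathcal I^{1/2}.
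\]
Thus $\mathcal I\le L^C$. Since $\mathcal N(\cdot;q)$ is subharmonic, $\E[\Theta^2\mathcal N(z_0;q)]\le L^C$. We conclude that, with probability tending to one, the periodic projection at $z_0$ has norm at most $L^C$ at both $0$ and $q$.

\paragraph{Return to the line.}
We restore the superscript $L$. On the event \eqref{event}, formula \eqref{resolvent} shows that the Floquet solution decaying at $\pm\infty$ grows by at most $L^C$ from $0$ to $\pm L$. By Lemma~\ref{lemgap}(b), with probability tending to one, $\Psi_\pm$ decays by a factor $\e^{-cL}$ on the same interval. The two solve the same equation there. So their directions at $0$ differ by at most $L^C\e^{-cL}$, and $\|P(z_0;0)-P^L(z_0;0)\|\le\e^{-cL/2}$. We conjugate by $T(z_0;0,q)$ and use Theorem~\ref{thmcauchy}(c). This gives $\|P(z_0;q)\|\le2\|P^L(z_0;q)\|+1$, and Theorem~\ref{thmweg} follows. \hfill$\square$

\section{The effective velocity}\label{sec6}

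Multiply \eqref{EOS} by $\eta$ and use \eqref{thouless}. The equation of state becomes
\[
\gamma(z)v(z)=-2\xi\eta-\int_{\C_+}\log\left|\frac{z-\ov w}{z-w}\right|v(w)\,\dd\mu(w).
\]
Taking the Laplacian gives its differential form. We supplement it with a condition at the boundary and at infinity.

\begin{problem}\label{probv}
Find a continuous function $v:\C_+\to\R$ such that, in the sense of distributions,
\begin{equation}\label{veq}
\Delta(\gamma v)=v\,\Delta\gamma,
\end{equation}
and such that, for some constant $C$,
\begin{equation}\label{vbc}
\gamma\,|v+2\xi|\le C\sqrt{\eta(\eta-\gamma)}.
\end{equation}
\end{problem}

\begin{theorem}\label{thmvel}
Problem~\ref{probv} has a unique solution $v$. Let $\K\subset\C_+$ be compact and let $a_0>0$. Let $J_t$ be the set of indices $j$ with $z_j\in\K$ and $|x_j|\le a_0t$. There are a constant $c>0$ and random variables $\varepsilon_t\to0$ in probability such that
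\begin{equation}\label{moving}
|\varphi_j(x,t)|^2\le\exp\big(\varepsilon_tt-c\,|x-x_j-v(z_j)t|\big)\qquad\text{for all }x\in\R,\ j\in J_t.
\end{equation}
If $x_j(t)$ is any point where $|\varphi_j(\cdot,t)|$ is maximal, then
\[
\frac1t\,\sup_{j\in J_t}\big|x_j(t)-x_j-v(z_j)t\big|\to0\qquad\text{in probability as }t\to\infty.
\]
\end{theorem}

The idea is that $v(z)$ is the slope of the space-time direction in which the Lyapunov exponent vanishes. Equation \eqref{veq} then follows from the subharmonicity of the exponent in all directions at once.

\paragraph{Growth rates in space-time.}
Let $u(z;q)=\log|\Psi_-(z;q)|$, normalized by $u(z;0)=0$. For $a\in\R$ put
\[
\nu_t(z)=\frac{u(z;0,t)}t,\qquad\lambda_t(z;a)=\frac1t\log\|T(z;(-at,0),(0,t))\|.
\]
Write $T=T(I-P(p))+TP(p)$, and recall that $|\Psi_+||\Psi_-|$ is a constant multiple of $\|P\|$. For any two points $p,q$ we obtain
\[
0\le\log\|T(z;p,q)\|-|u(z;q)-u(z;p)|\le\log\big(\|P(z;p)\|+\|P(z;q)\|\big).
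\]
By \eqref{gammaS} and the ergodic theorem, $u(z;-at,0)/t\to-a\gamma(z)$ in $L^1(\Pro)$. So \eqref{wegner} and Theorem~\ref{thmweg} give, for each $z$ and $a$,
\begin{equation}\label{approx}
\lambda_t(z;a)-|\nu_t(z)+a\gamma(z)|\to0\qquad\text{in probability}.
\end{equation}
By \eqref{path}, both $\lambda_t$ and $|\nu_t|$ are bounded by $\eta(|a|+2|\xi|+t^{-1}\int_0^t|\psi(0,t')|\dd t')$. The last term is tight by Theorem~\ref{thmcauchy}(b). So \eqref{approx} also holds in $L^1_{\rm loc}(\C_+)$, in probability.

The functions $\lambda_t(\cdot;a)$ are subharmonic and nonnegative, and hence they form a tight family in $L^1_{\rm loc}$. The same is true of $\nu_t$, because $4\gamma\nu_t=\lambda_t(\cdot;1)^2-\lambda_t(\cdot;-1)^2+o(1)$. Let $\nu$ be the limit in law of $\nu_t$ along some sequence $t\to\infty$. By \eqref{approx}, almost surely
\begin{equation}\label{allsub}
|\nu+a\gamma|\ \text{ is subharmonic for every rational }a,
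\end{equation}
after modification on a null set.

\paragraph{The equation of state.}
By \eqref{allsub} the function $\nu$ is locally bounded. On any disc with closure in $\C_+$, the functions $a\gamma\pm\nu$ are positive for large $a$, and hence subharmonic. So $|\Delta\nu|\le a\Delta\gamma$ there. By Theorem~\ref{thmloc}(i) the right side is bounded, and we may take $\nu\in C^1$.

Put $v=-\nu/\gamma$, and let $a_1<v(z_0)<a_2$ be rational. Near $z_0$ we have $\nu+a_1\gamma<0<\nu+a_2\gamma$. By \eqref{allsub},
\[
a_1\Delta\gamma\le-\Delta\nu\le a_2\Delta\gamma\qquad\text{near }z_0.
\]
Since $a_1$ and $a_2$ are arbitrary, $v$ satisfies \eqref{veq}.

\paragraph{The boundary condition and uniqueness.}
At every time $\E S(\n_-)=\gamma/\eta$. Indeed $u(x,t)-u(x,0)$ is stationary in $x$ and integrable, so the mean spatial increment of $u$ does not depend on $t$. It follows that $\E(1-S(\n_-)^2)\le2(\eta-\gamma)/\eta$.

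Integrate \eqref{growth} along the segment from $(2\xi t,0)$ to $(0,t)$, on which $\dd x+2\xi\,\dd t=0$. Theorem~\ref{thmcauchy}(b) and the Cauchy--Schwarz inequality give
\[
\E\,|u(z;0,t)-u(z;2\xi t,0)|\le Ct\sqrt{\eta(\eta-\gamma)}.
\]
By Fatou's lemma, for almost every $z$,
\begin{equation}\label{nubc}
\E\,|\nu-2\xi\gamma|\le C\sqrt{\eta(\eta-\gamma)}.
\end{equation}

Let $\nu^{(1)}$ and $\nu^{(2)}$ be independent limits, possibly along different sequences. Their difference $d$ solves $\Delta d=(\Delta\gamma/\gamma)\,d$ with a nonnegative coefficient, so $|d|$ is subharmonic. Then $H=\E|d|$ is subharmonic as well, and $0\le H\le C\sqrt{\eta(\eta-\gamma)}\le C\eta$ by \eqref{nubc}. In particular $H$ vanishes on the real axis. The Poisson formula for a half-disc gives
\[
H(z)\le\frac{C\eta}r\int_0^\pi H(r\e^{i\theta})\sin\theta\,\dd\theta,\qquad r\ge2|z|.
\]
By Theorem~\ref{thmtrace} and dominated convergence, the right side tends to zero as $r\to\infty$. So $H=0$.

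Thus $\nu$ is deterministic and does not depend on the sequence. By \eqref{nubc}, $v=-\nu/\gamma$ solves Problem~\ref{probv}. The same argument, applied to the difference of two solutions, proves uniqueness. By \eqref{approx} we now have, for every $a$,
\begin{equation}\label{limit}
\lambda_t(\cdot;a)\to\gamma\,|a-v|\qquad\text{in }L^1_{\rm loc}(\C_+),\text{ in probability}.
\end{equation}

\paragraph{Motion of the eigenfunctions.}
The limit in \eqref{limit} is continuous and $\lambda_t$ is subharmonic. By the sub-mean value inequality,
\[
\sup_{z\in\K}\big(\lambda_t(z;a)-\gamma(z)|a-v(z)|\big)_+\to0\qquad\text{in probability}.
\]
This bound holds at every point of $\K$, and in particular at the eigenvalues. By stationarity we may translate both endpoints by any fixed multiple of $t$. By \eqref{path}, moving an endpoint horizontally by $y$ changes $\log\|T\|$ by at most $\eta|y|$. Using finite nets for $a$ and $x/t$, we obtain for every $a_1>0$
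\begin{equation}\label{flat}
\frac1t\sup_{z\in\K,\ |x|\le a_1t}\log\|T(z;(x-v(z)t,0),(x,t))\|\to0\qquad\text{in probability}.
\end{equation}
Apply this matrix at $z=z_j$ to the vector $\varphi_j(x-v(z_j)t,0)$, and use \eqref{sule}. This gives \eqref{moving} for $|x|\le a_1t$.

For larger $x$ let
\[
\mathcal M_t=\sup_{X>0}\frac1{Xt}\int_{-X}^X\int_0^t|\psi(y,t')|\,\dd t'\,\dd y.
\]
These variables are tight, by Theorem~\ref{thmcauchy}(b) and the maximal ergodic inequality. Given $\varepsilon\in(0,1)$, there is a point $y$ with $|y-x|\le\varepsilon|x|$ and $\int_0^t|\psi(y,t')|\dd t'\le t\mathcal M_t/\varepsilon$. The path through $(y,0)$ and $(y,t)$ gives
\[
\log\|T(z;(x,0),(x,t))\|\le\eta\big(2\varepsilon|x|+2|\xi|t+t\mathcal M_t/\varepsilon\big).
\]
Choose $\varepsilon$ small and then $a_1$ large. With probability as close to one as we wish, the right side is at most $c|x|/8$ for all $|x|\ge a_1t$ and $z\in\K$, where $c$ is the constant in \eqref{sule}. Then \eqref{sule} gives \eqref{moving} in this range, with $c/2$ in place of $c$.

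Finally, the normalization gives $\int|\varphi_j(x,t)|^2\dd x\ge2$. By \eqref{moving}, at least half of this integral comes from an interval of length $o(t)$. So $|\varphi_j(x_j(t),t)|^2\ge1/t$, with probability tending to one. Comparing with \eqref{moving} gives $|x_j(t)-x_j-v(z_j)t|=o(t)$, uniformly in $j\in J_t$. This completes the proof of Theorem~\ref{thmvel}. \hfill$\square$

\begin{remark}
By \eqref{thouless} and Problem~\ref{probv}, the velocity depends on the law of the datum only through $\mu$. Two random waves with the same density of states therefore transport their solitons at the same speeds, although neither is assumed to be in equilibrium.
\end{remark}

\appendix
\section{Proof of Lemma~\ref{lemdens}}\label{app}

We take $k=0$ and treat $T_0$. The argument for $T_0^{-1}$ is the same. We use the standard density estimate of the Malliavin calculus; see \cite[Section 2.1]{Nu}, and \cite{Ta} for functionals with values in a manifold. It says that a smooth Gaussian functional with values in $\C\mathbb P^1$ has a bounded density if the least eigenvalue $\sigma$ of its Malliavin matrix has all negative moments. The bound is polynomial in finitely many moments of $\sigma^{-1}$ and of the Malliavin derivatives.

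Fix $\beta$, and let $\varphi$ solve $\varphi_x=A\varphi$ with $\varphi(0)=\n$. Then $\e^{-\eta}\le|\varphi|\le\e^\eta$ on $[0,1]$. By Duhamel's formula and \eqref{path}, the $m$-th derivative of $\varphi(1)$ with respect to the potential has a kernel bounded by $C_m\e^\eta$. So every Malliavin derivative of the direction of $\varphi(1)$ is bounded by $C\e^{C\eta}$. It remains to bound $\sigma$ from below.

A variation $h\in H^s_0(0,1)$ of the potential gives
\[
\delta\varphi(1)\wedge\varphi(1)=\int_0^1\big(h\varphi_2^2+\ov h\varphi_1^2\big)\dd x.
\]
Hence $\sigma\ge c\,\e^{-4\eta}\min_{|\lambda|=1}\|\lambda\varphi_2^2+\ov\lambda\,\ov\varphi_1^2\|^2_{H^{-s}(0,1)}$. Multiplying $\varphi$ by a phase, we may assume that the minimum is attained at $\lambda=1$. Put
\[
r=\varphi_2^2+\ov\varphi_1^2,\qquad\Lambda=\e^\eta\big(1+|z|+\|\psi_0\|_{C^1[0,1]}\big).
\]
Then $\|r\|_{C^2}\le C\Lambda^C$. By interpolation, $\|r\|_{C^1}\le C\Lambda^C\sigma^a$ for some $a=a(s)>0$.

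The equation for $\varphi$ gives
\[
r_x=2i\ov z\,r-4\eta\varphi_2^2-4i\,\ov{\psi_0}\,\im(\varphi_1\varphi_2).
\]
One of the two factors of $r=(\varphi_2+i\ov\varphi_1)(\varphi_2-i\ov\varphi_1)$ has modulus at least $|\varphi|$. So $\varphi_2=\pm i\ov\varphi_1+O(|r|/|\varphi|)$, and both $|\varphi_2|^2$ and $|\im(\varphi_1\varphi_2)|$ equal $\frac12|\varphi|^2+O(|r|)$. Taking moduli in the formula for $r_x$, we obtain
\[
\sup_{[0,1]}\big||\psi_0|-\eta\big|\le C\Lambda^C\|r\|_{C^1}\le C\Lambda^C\sigma^a.
\]
For distinct points $y_1,\dots,y_m\in(0,1)$, the Gaussian vector $(G_0(y_i))_{i\le m}$ has a bounded density on $\C^m$. So, given $\beta$, the probability that the left side is less than $\delta\le1$ is at most $C_m((1+\eta)\delta)^m$, for every $m$. The conditional moments of $\Lambda$ are polynomial in $\e^\eta(b_0+|z|)$. Therefore, for every $p$,
\[
\E'\sigma^{-p}\le C_p\big(\e^\eta(b_0+|z|)\big)^{C_p},
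\]
and the lemma follows. \hfill$\square$

\end{document}
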